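\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Kakeya maximal problem for $k$-geodesics]{Kakeya maximal problem for $k$-geodesics: planes and quaternionic lines}
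\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kakeya maximal function for real lines in $\R^n$ has critical exponent $n$. We show that the same statement for quaternionic lines in $\HH^n$ is false for every $n\ge4$, and that the true exponent is $2n-O(n^{2/3})$. The upper bound comes from a symmetrization theorem for $k$-dimensional sections of arbitrary sets. For $k\le2$ this theorem reduces the Kakeya maximal problem for any set of directions to the case of concurrent planes. For $k\ge3$ no such reduction is possible, and we find the best exponent that is valid for all nondegenerate linear families of $k$-planes.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the maximal function form of the Kakeya problem for $k$-geodesics, that is, for totally geodesic submanifolds of dimension $k$. Gan \cite{Gan} proposed to study their unions in homogeneous spaces, and found the sharp dimension bound for unions of sub-Grassmannians. We consider the projective spaces $\F P^n$, where $\F=\R,\CC,\HH$. Their projective lines are $k$-geodesics with $k=1,2,4$. In an affine chart they become a family of $k$-planes, so we begin with general families of $k$-planes in $\R^N$.

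For $V\in G(k,N)$, let $V_\de$ be the $\de$-neighborhood of the unit ball of $V$. Put
\[
\cK_\de f(V)=\sup_{x\in\R^N}\frac1{|V_\de|}\int_{V_\de+x}|f|,\qquad
\cB_\de f(V)=\frac1{|V_\de|}\int_{V_\de}|f|.
\]
The first operator is the Kakeya maximal function. The second sees only the bush of planes through the origin.

\begin{definition}
Let $\sigma$ be a finite Borel measure on $G(k,N)$. The critical exponent $p(\sigma)$ is the infimum of those $p\ge1$ for which $\|\cK_\de\|_{L^p(\R^N)\to L^p(\sigma)}\le C_\e\de^{-\e}$ for every $\e>0$. When $\sigma$ is the invariant measure on the set of $\F$-lines through the origin of $\F^n$, we write $p_\F(n)$.
\end{definition}

Testing on a $\de$-ball gives $p(\sigma)\ge N/k$, and so $p_\F(n)\ge n$.

\begin{conjecture}[Kakeya maximal conjecture]\label{conj}
$p_\R(n)=n$.
\end{conjecture}

\begin{remark}
This formulation is due to Bourgain \cite{Bo}. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$. Conjecture \ref{conj} in all dimensions follows from OpenAI's recent proof of the local smoothing conjecture \cite{OA}; see also the exposition \cite{XW}. Its analog holds over every finite field \cite{Dv,EOT}. For the family of all $k$-planes, see \cite{Ch,Bo}. Restricted families of planes were studied in \cite{Ro,DMV,LPSW}.
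\end{remark}

Now that real lines are understood, the next question is the following.

\begin{question}\label{Q}
Is $p_\F(n)=n$ for $\F=\CC$ and $\F=\HH$? More generally, for which families of $k$-planes is the bush the worst configuration?
\end{question}

\subsection{Kakeya problem in projective spaces}

The first part of Question \ref{Q} has a positive answer over $\CC$ and a negative answer over $\HH$. In the quaternionic case the exponent asymptotically doubles.

\begin{theorem}[Main theorem]\label{main}
We have $p_\CC(n)=n$ for all $n\ge2$. On the other hand, there is an absolute constant $C$ such that for all $n\ge4$,
\[
\max\{n+1,\ 2n-Cn^{2/3}\}\le p_\HH(n)\le 2n-1.
\]
\end{theorem}

\begin{remark}
A set containing a quaternionic line in every direction contains a real line in every direction, so it has full dimension by \cite{OA}. Thus over $\HH$ the set conjecture is true while the maximal conjecture is false. We do not determine $p_\HH(n)$ exactly, and we do not know whether $p_\HH(3)=3$.
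\end{remark}

\subsection{Kakeya problem for general families of \texorpdfstring{$k$}{k}-planes}

Throughout the paper $\de$ is small and $L=\log(1/\de)$. We write $N_\de(E)$ for the $\de$-neighborhood of $E$, and
\[
S_\de E(V)=\sup_{x\in\R^N}\cH^k\big(N_\de(E)\cap(V+x)\big),\qquad V\in G(k,N).
\]
All our upper bounds come from a symmetrization that moves the largest sections of a set to the origin, in all directions at once.

\begin{theorem}\label{sym}
For every nonempty $E\subset B^N(0,1)$ there is a compact set $E^*$, star-shaped about the origin, such that $|E^*|\le L^{C_N}|N_\de(E)|$ and
\begin{equation}\label{symineq}
\cH^k(E^*\cap V)\ge S_\de E(V)^{\max\{1,k/2\}}
\end{equation}
for all $1\le k<N$ and all $V\in G(k,N)$. For each $k$, no power smaller than $\max\{1,k/2\}$ works for all $N$.
\end{theorem}

This answers the second part of Question \ref{Q} when $k\le2$, with no assumption on the set of directions.

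\begin{corollary}\label{bush}
Let $k\in\{1,2\}$ and $N/k\le p\le q\le\infty$. For every finite Borel measure $\sigma$ on $G(k,N)$,
\[
\|\cB_\de\|_{L^p\to L^q(\sigma)}\le\|\cK_\de\|_{L^p\to L^q(\sigma)}\le L^{C_N}\|\cB_\de\|_{L^p\to L^q(\sigma)}.
\]
For each $k\ge3$ there are $N$, $\sigma$ and $p=q>N/k$ for which the second inequality fails by a power of $\de$.
\end{corollary}

To get explicit exponents we consider \emph{linear families}. Let $N=k+d$, and let $B(t)=\sum_{i=1}^kt_iB_i$, where the $B_i$ are real $d\times d$ matrices. Fix a ball $Y\subset\R^d$ centered at the origin, and put
\[
V_y=\{(t,B(t)y):t\in\R^k\},\qquad y\in Y.
\]
Let $p(B)$ be the critical exponent of Lebesgue measure in $y$. We call $B$ \emph{nondegenerate} if $\det B(t)\ne0$ for $t\neq0$. In a chart, the $\F$-lines form the nondegenerate family $B(t)y=ty$, where $t\in\F$ and $y\in\F^{n-1}$.

\begin{theorem}\label{linear}
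Let $k\ge2$. Suppose that $\det B$ does not vanish identically on a two-dimensional subspace $P\subset\R^k$. Let $m\ge0$ be the largest multiplicity of a real linear factor of $(\det B)|_P$. Then
\[
p(B)\le1+\max\{d/2,\ m\},
\]
with equality when $k=2$. In particular, $p(B)\le1+d/2$ for every nondegenerate family. For every $k\ge2$ this bound is attained by nondegenerate families with arbitrarily large $d$.
\end{theorem}

For a nondegenerate family the bush predicts the exponent $N/k=1+d/k$. So the worst case improves when $k$ goes from $1$ to $2$, and then stops improving.

\subsection{Key ideas in the proof}

For the upper bounds we regard $\R^N$ as a subspace of $(\R^3)^N$ and attach to $E$ a quaternionic plurisubharmonic function $U$. The set $E^*$ is read off from the values of $U$ at distant real points. The use of the quaternionic Monge--Amp\`ere operator in this area is due to OpenAI \cite{OA}, and the case $k=1$ of Theorem \ref{sym} is a form of the Kakeya estimate that follows from their work. We use an envelope in the style of Bedford and Taylor \cite{BT}, and we prove everything we need about it.

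The new step is $k=2$. We restrict $U$ to $\R^3\times\R^3$. Its Dirichlet energy in the second variable is superharmonic in the first, and a rotational symmetry bounds that energy by the real values of $U$.

For the lower bounds we arrange the planes so that they focus along spheres. For some families this is easy. For quaternionic lines it requires a determinant of degree $4(n-1)$ that is almost entirely a power of $|t|^2-1$. We build one from a Poisson bracket identity and an interpolation lemma for Lagrangian planes in $\CC^4$. The construction was suggested by the linear algebra of instanton bundles \cite{ADHM}, but the proof is elementary.

\subsection{Structure of the paper}

Section \ref{sec2} contains all the examples. Section \ref{sec3} collects facts from potential theory. In Section \ref{sec4} we construct $U$ and estimate it. Section \ref{sec5} completes the proofs. The interpolation lemma is proved in the appendix.

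\section{Sharp examples}\label{sec2}

We write $A\lesssim A'$ for $A\le CA'$. The constant may depend on the dimensions, and on the linear family and the exponent when these are present. It never depends on $\de$ or $E$.

\begin{lemma}\label{focus}
Let $A$ be a real $d\times d$ matrix, and put
\[
T_\de=\{t\in\R^k:\ |t|\le2,\ |\det(A+B(t))|\le\de\}.
\]
If $|T_\de|\gtrsim\de^\gamma$ for all small $\de$, then $p(B)\ge1+1/\gamma$. In particular, if $\det(A+B(t))$ vanishes to order at least $m$ along a piece of smooth hypersurface in $\{|t|<2\}$, then $p(B)\ge m+1$.
\end{lemma}

\begin{proof}
Choose a ball of small fixed radius whose intersection $T'$ with $T_\de$ has measure $\gtrsim\de^\gamma$. Let
\[
F=\{(t,z):t\in T',\ \operatorname{dist}(z,(A+B(t))Y)\le C\de\}.
\]
If $s_1,\dots,s_d$ are the singular values of $A+B(t)$, the slice of $F$ at $t$ has measure $\lesssim\prod(s_i+\de)\lesssim\de$. Hence $|F|\lesssim\de|T'|$.

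For $y\in Y$, the plane $V_y+(0,Ay)$ is the graph of $t\mapsto(A+B(t))y$. Hence $\cK_\de1_F(V_y)\gtrsim|T'|$. The operator norm on $L^p$ is therefore $\gtrsim\de^{(\gamma(p-1)-1)/p}$. This is a negative power of $\de$ when $p<1+1/\gamma$.
\end{proof}

\subsection{Clifford families}\label{cliff}

Let $k\ge2$ and $d=2^r$ with $r\ge k$. Put
\[
B_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(r-i)}.
\]
These matrices are symmetric, traceless and anticommuting, and $B_i^2=I$. So $B(t)$ has eigenvalues $\pm|t|$, each with multiplicity $d/2$. The family is nondegenerate, and
\[
\det(I+B(t))=(1-|t|^2)^{d/2}.
\]
Lemma \ref{focus} gives $p(B)\ge1+d/2$. This proves the last sentence of Theorem \ref{linear}, given the upper bound.

Next consider the bush. The map $(t,y)\mapsto(t,B(t)y)$ is injective for $t\ne0$ and has Jacobian $|t|^d$. Let $f_\de$ be the average of $|f|$ over balls of radius $C\de$. For $p>N/k$, H\"older's inequality gives
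\[
\int_Y\cB_\de f(V_y)^p\,dy\lesssim\Big(\int_{|t|\le2}|t|^{-\frac d{p-1}}dt\Big)^{p-1}\int_Y\!\int f_\de(t,B(t)y)^p|t|^d\,dt\,dy\lesssim\|f\|_p^p.
\]
For $k\ge3$ we have $N/k<1+d/2$. This proves the last sentence of Corollary \ref{bush}.

Finally, let $E=\{(t,(I+B(t))y):|t|=1,\ y\in Y\}$, dilated to fit in the unit ball. Then $|N_\de(E)|\lesssim\de^{1+d/2}$, and $S_\de E(V_y)\gtrsim\de$ for all $y\in Y$. Suppose that \eqref{symineq} holds with a power $\theta$. The sets $E^*_y=\{t:(t,B(t)y)\in E^*\}$ then have measure $\gtrsim\de^\theta$, so
\[
|E^*|\ge\int_Y\int_{E^*_y}|t|^d\,dt\,dy\gtrsim\de^{\theta(d+k)/k}.
\]
This forces $\theta\ge k(d+2)/(2(d+k))$, which tends to $k/2$ as $d\to\infty$. Taking $E$ to be a point shows that $\theta\ge1$ for every $k$. So the power in Theorem \ref{sym} is optimal.

\subsection{Quaternionic lines in every dimension \texorpdfstring{$n\ge4$}{n at least 4}}\label{small}

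In the rest of this section, $B(t)$ is left multiplication by $t=t_0+t_1\bi+t_2\bj+t_3\bk$ on $\HH^{n-1}$. Consider the matrix
\[
G=\begin{pmatrix}1&\bi&\bj&0\\0&1&0&\bj\\0&0&1&-\bi\\ \bk/2&0&0&1\end{pmatrix}.
\]
It annihilates the column $(2\bk,-\bj,\bi,1)^T$. So its last column is a right linear combination of the other three, and $G=G_1G_2$ with quaternionic matrices of sizes $4\times3$ and $3\times4$.

In the determinant of the real matrix $I+\re(tG)$, the two $3$-cycles cancel. Therefore
\[
\det(I+\re(tG))=(1+t_0)^4.
\]
Using row vectors, define $\iota:\R^4\to\HH^3$ by $\iota(s)=sG_1$, and $\pi:\HH^3\to\R^4$ by $\pi(z)=\re(zG_2)$. Then $\pi(t\,\iota(s))=s\re(tG)$.

Let $A$ be the real linear map of $\HH^{n-1}$ that equals $\iota\pi$ on the first three coordinates and $z\mapsto\re z$ on each of the other $n-4$. The identity $\det(I+XX')=\det(I+X'X)$ gives $\det(I+B(t)A)=(1+t_0)^n$. For $t\neq0$ it follows that
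\[
\det(A+B(t))=\det B(t)\,\det(I+B(t^{-1})A)=|t|^{2n-4}(|t|^2+t_0)^n.
\]
This vanishes to order at least $n$ on a sphere. By Lemma \ref{focus}, $p_\HH(n)\ge n+1$.

\subsection{Quaternionic lines in high dimension}\label{large}

For an integer $e\ge0$, put
\[
m=\binom{e+3}3,\qquad j=j_e=\Big\lceil\frac{(e+1)(e+12)}6\Big\rceil,\qquad a=j(e+2).
\]
Note that $a\le m+2(e+2)^2$.

\begin{proposition}\label{pencil}
There is a complex $2a\times2a$ matrix $A$ such that $\det(A+T\otimes I_a)$, as a polynomial in the complex $2\times2$ matrix $T$, is divisible by $(\det T-1)^m$.
\end{proposition}

Fix a symplectic form on $\CC^4$, and let $\{\cdot,\cdot\}$ be its Poisson bracket. Let $W$ be the space of homogeneous polynomials of degree $e$ on $\CC^4$, so that $\dim W=m$. We need the following fact, which is proved in the appendix.

\begin{lemma}\label{interp}
There are Lagrangian planes $\Lambda_1,\dots,\Lambda_j\subset\CC^4$ such that no nonzero element of $W$ vanishes on all of them.
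\end{lemma}

\begin{proof}[Proof of Proposition \ref{pencil}]
\emph{Step 1: an operator with the right determinant.} For linear forms $\alpha,\beta$ on $\CC^4$, define $R=R(\alpha,\beta):W\to W$ by
\[
Rh=\alpha\{\beta,h\}-\beta\{\alpha,h\}+(e+1)\{\alpha,\beta\}h.
\]
Suppose that $\{\alpha,\beta\}\ne0$. Complete $\alpha,\beta$ to a basis by two linear forms that Poisson commute with both. A monomial of total degree $i$ in $\alpha,\beta$ is an eigenvector of $R$, with eigenvalue $(e+1-i)\{\alpha,\beta\}$. Therefore
\begin{equation}\label{detR}
\det R=c_e\{\alpha,\beta\}^m,\qquad c_e\ne0.
\end{equation}

\emph{Step 2: factoring $R$ on a Lagrangian plane.} Let $\Lambda$ be a Lagrangian plane. Choose linear coordinates $(x,y)\in\CC^2\times\CC^2$ in which $\Lambda=\{y=0\}$ and
\[
\{f,g\}=\nabla_xf\cdot\nabla_yg-\nabla_yf\cdot\nabla_xg.
\]
Write $\alpha=\alpha_0\cdot x+\alpha_1\cdot y$, and similarly for $\beta$. For $u,v\in\CC^2$ put $u\wedge v=u_1v_2-u_2v_1$. Let $P_i$ be the space of forms of degree $i$ in $x$. Define $\partial_\alpha=\alpha_0\wedge\nabla_x$, and define $D_\alpha:W\to P_{e+1}$ by
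\[
D_\alpha h=\frac{\alpha_0\cdot x}{e+2}\,h_1-(x\wedge\alpha_1)h_0,\qquad
h_0=h|_{y=0},\quad h_1=(x\wedge\nabla_yh)|_{y=0}.
\]
Both $\partial_\alpha$ and $D_\alpha$ are linear in $\alpha$. We claim that
\begin{equation}\label{factor}
\partial_\alpha D_\beta h-\partial_\beta D_\alpha h=(Rh)|_\Lambda.
\end{equation}

The forms $h_0,h_1$ have degree $e$. Euler's identity and the identity $(u\wedge v)(u'\wedge v')=(u\cdot u')(v\cdot v')-(u\cdot v')(v\cdot u')$ give
\begin{align*}
\partial_\alpha\big((\beta_0\cdot x)h_1\big)-\partial_\beta\big((\alpha_0\cdot x)h_1\big)&=(e+2)(\alpha_0\wedge\beta_0)h_1,\\
\partial_\alpha\big((x\wedge\beta_1)h_0\big)&=(\alpha_0\cdot x)\,\beta_1\cdot\nabla h_0-(e+1)(\alpha_0\cdot\beta_1)h_0.
\end{align*}
On the other hand, on $\Lambda$ we have
\[
\alpha\{\beta,h\}-\beta\{\alpha,h\}=(\alpha_0\wedge\beta_0)h_1-(\alpha_0\cdot x)\,\beta_1\cdot\nabla h_0+(\beta_0\cdot x)\,\alpha_1\cdot\nabla h_0.
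\]
Since $\{\alpha,\beta\}=\alpha_0\cdot\beta_1-\beta_0\cdot\alpha_1$, these formulas prove \eqref{factor}.

\emph{Step 3: a matrix that is linear in $(\alpha,\beta)$.} Apply Step 2 to each plane $\Lambda_i$ of Lemma \ref{interp}, and mark the resulting objects with a superscript $i$. Let
\[
X=W\oplus(P_{e+2})^j,\qquad Z=(P_{e+1})^j,
\]
so that $\dim Z=a$. Define $M_\alpha:X\to Z$ by
\[
M_\alpha\big(h,(g_i)_i\big)=\big(D^i_\alpha h+\partial^i_\alpha g_i\big)_i,
\]
and put $M(\alpha,\beta)=(M_\alpha,M_\beta):X\to Z\oplus Z$.

Let $\Omega$ be the set of pairs $(\alpha,\beta)$ with $\alpha_0^i\wedge\beta_0^i\ne0$ for all $i$. On $\Omega$, the operators $\partial^i_\alpha,\partial^i_\beta$ are derivatives in two independent directions. By the polynomial Poincar\'e lemma, the sequence
\begin{equation}\label{exact}
0\longrightarrow(P_{e+2})^j\xrightarrow{\ M(\alpha,\beta)\ }Z\oplus Z\xrightarrow{\ \Psi\ }(P_e)^j\longrightarrow0
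\end{equation}
is exact, where $\Psi(f,f')=(\partial^i_\alpha f'_i-\partial^i_\beta f_i)_i$. By \eqref{factor},
\begin{equation}\label{comp}
\Psi M(\alpha,\beta)\big(h,(g_i)_i\big)=\big((Rh)|_{\Lambda_i}\big)_i.
\end{equation}
By \eqref{detR} and Lemma \ref{interp}, $M(\alpha,\beta)$ is injective whenever $(\alpha,\beta)\in\Omega$ and $\{\alpha,\beta\}\ne0$.

Fix $(\phi_1,\phi_2)\in\Omega$ with $\{\phi_1,\phi_2\}=1$. Let $X'$ be a complement of the image of $M(\phi_1,\phi_2)$ in $Z\oplus Z$. As $\phi_1,\phi_2$ are independent, we can extend $M_\alpha$ to $X\oplus X'$, linearly in $\alpha$, so that $M(\phi_1,\phi_2)$ is the inclusion on $X'$. Now $M(\alpha,\beta)$ is a square matrix of size $2a$, and $M(\phi_1,\phi_2)$ is invertible.

Near any point of $\Omega$, split \eqref{exact} holomorphically. Then $\det M(\alpha,\beta)$ is a nonvanishing holomorphic function times the determinant of
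\[
\Psi M(\alpha,\beta):W\oplus X'\to(P_e)^j.
\]
By \eqref{comp}, this map factors holomorphically through $R\oplus I$. So $\det M(\alpha,\beta)$ vanishes to order at least $m$ along the part of the quadric $\{\alpha,\beta\}=0$ that lies in $\Omega$. The quadratic form $\{\alpha,\beta\}$ has rank $8$. It is therefore irreducible, and it divides none of the rank $4$ forms $\alpha_0^i\wedge\beta_0^i$. Hence $\{\alpha,\beta\}^m$ divides the polynomial $\det M(\alpha,\beta)$.

\emph{Step 4: coordinates.} Choose linear forms $\phi_3,\phi_4$ that Poisson commute with $\phi_1,\phi_2$ and satisfy $\{\phi_3,\phi_4\}=-1$. Put
\[
\alpha=T_{11}\phi_1+T_{12}\phi_2+\phi_3,\qquad\beta=T_{21}\phi_1+T_{22}\phi_2+\phi_4.
\]
Then $\{\alpha,\beta\}=\det T-1$ and
\[
M(\alpha,\beta)=(T\otimes I_a)M(\phi_1,\phi_2)+M(\phi_3,\phi_4).
\]
We take $A=M(\phi_3,\phi_4)M(\phi_1,\phi_2)^{-1}$.
\end{proof}

Regard $\HH$ as a right complex vector space. Left multiplication by $t$ is then a complex $2\times2$ matrix $T$ with $\det T=|t|^2$, and on $\HH^a$ it acts as $T\otimes I_a$. The real determinant of a complex linear map is the squared modulus of its complex determinant.

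Suppose that $a\le n-1$, and extend the map $A$ of Proposition \ref{pencil} by zero to $\HH^{n-1}$. Then $\det(A+B(t))$ vanishes to order at least $2m$ on $|t|=1$, so Lemma \ref{focus} gives $p_\HH(n)\ge2m+1$. For large $n$, choose the largest $e$ with $\binom{e+3}3+2(e+2)^2\le n-1$. Then $m\ge n-O(n^{2/3})$, and
\[
p_\HH(n)\ge2n-Cn^{2/3}.
\]
The remaining values of $n$ are covered by enlarging $C$.

\section{Preliminary}\label{sec3}

\subsection{Plurisubharmonic functions}

Write points of $\R^{3N}$ as $q=(q_1,\dots,q_N)$ with $q_a\in\R^3$. Identify $\R^3$ with the imaginary quaternions, with basis $e_1,e_2,e_3$. For $\theta\in\R^N$ and $\tau\in\R^3$, put $\theta\otimes\tau=(\theta_1\tau,\dots,\theta_N\tau)$. We identify $x\in\R^N$ with $x\otimes e_1$, and call such points \emph{real}.

To a real symmetric $3N\times3N$ matrix $S$ we attach the quaternionic Hermitian matrix
\[
\bH(S)_{ab}=\sum_{\mu,\nu=1}^3S_{a\mu,b\nu}\,e_\mu\overline{e_\nu}.
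\]
Then $\bH(I)=3I$ and $\bH(\zeta\zeta^T)=\zeta\zeta^*$, where on the right $\zeta\in\R^{3N}$ is read as a column of quaternions. So $S\ge0$ implies $\bH(S)\ge0$. For a function $u$,
\begin{equation}\label{entries}
\bH(D^2u)_{ab}=\nabla_a\cdot\nabla_bu-\nabla_a\times\nabla_bu.
\end{equation}

Let $\Phi(S)$ be the Moore determinant of $\bH(S)$, that is, the product of its $N$ real eigenvalues. It is a homogeneous polynomial of degree $N$ in $S$ (see \cite{Al}). By the min-max principle, $0\le\bH(S)\le\bH(S')$ implies $0\le\Phi(S)\le\Phi(S')$.

For $\xi\in\HH^N$ and $\eta>0$, the operator $u\mapsto\xi^*\bH(D^2u)\xi+\eta\Delta u$ is elliptic with constant coefficients. We call $u$ \emph{plurisubharmonic} (psh) if it is subharmonic for all these operators. For $u\in C^{1,1}$ this means that $\bH(D^2u)\ge0$ almost everywhere.

The usual operations on subharmonic functions preserve this class: positive combinations, translation, mollification, gluing by maxima, and upper regularized suprema. The class is also invariant under $GL_N(\R)$ acting on the index $a$, and under simultaneous rotation of all the $q_a$. Indeed, both operations replace $\bH$ by a matrix of the form $g^*\bH g$. Similarly, the restriction of a smooth psh function to $x+V\otimes\R^3$ is psh for every subspace $V\subset\R^N$. By mollification, the same holds for continuous psh functions. When $V$ is a line, psh means subharmonic on $\R^3$.

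We will use the smoothed maximum
\[
{\max}_\eta(s,t)=\tfrac12\big(s+t+\chi_\eta(s-t)\big),
\]
where $\chi_\eta$ is smooth, even and convex, and $\chi_\eta(s)=|s|$ for $|s|\ge\eta$. It is convex and nondecreasing in each variable, so it preserves psh functions. It lies between $\max(s,t)$ and $\max(s,t)+\eta/2$.

\begin{lemma}\label{null}
Let $u,v$ be $C^{1,1}$ functions on a ball that agree near its boundary. Then $\Phi(D^2u)$ and $\Phi(D^2v)$ have the same integral over the ball.
\end{lemma}

\begin{proof}
Multiply both functions by a cutoff that equals $1$ near the support of $u-v$. It then suffices to show that $\int\Phi(D^2\varphi)=0$ for compactly supported $\varphi\in C^{1,1}$. By mollification we may assume that $\varphi$ is smooth.

Let $\widetilde\Phi$ be the symmetric $N$-linear form of $\Phi$. If $\zeta_1+\dots+\zeta_N=0$, then $\sum s_i\zeta_i\zeta_i^*$ is singular for all real $s_i$. Hence $\widetilde\Phi(\zeta_1\zeta_1^T,\dots,\zeta_N\zeta_N^T)=0$. By Fourier inversion, $\int\Phi(D^2\varphi)$ is a constant multiple of
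\[
\int_{\zeta_1+\dots+\zeta_N=0}\widetilde\Phi(\zeta_1\zeta_1^T,\dots,\zeta_N\zeta_N^T)\prod_i\widehat\varphi(\zeta_i)=0.\qedhere
\]
\end{proof}

\subsection{Chains of balls in \texorpdfstring{$\R^3$}{R3}}

\begin{lemma}\label{chain}
Let $p_1,\dots,p_J\in\R^3$ be $\de$-separated points on a line or on a circle. Let $u>0$ be continuous and superharmonic on $\R^3$, with $u\ge h$ on each ball $B(p_i,\de)$. Then
\begin{equation}\label{chain1}
u(z)\gtrsim\frac{h\de}{\log(2+J)}\sum_i\frac1{\de+|z-p_i|}.
\end{equation}
If in addition $u$ is smooth and is a multiple of $1/|z|$ near infinity, then
\begin{equation}\label{chain2}
\int|\nabla u|^2\gtrsim\frac{h^2J\de}{\log(2+J)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v(z)=\sum_i\min\{1,\de/|z-p_i|\}$. A ball of radius $\rho\ge\de$ contains $\lesssim\rho/\de$ of the points, so $v\lesssim\log(2+J)$. The function $v$ is harmonic off the balls and tends to $0$ at infinity. So \eqref{chain1} follows from the minimum principle.

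The measure $-\Delta v$ lives on the boundaries of the balls and has total mass $4\pi J\de$. Hence $\int\nabla u\cdot\nabla v\gtrsim hJ\de$ and $\int|\nabla v|^2\lesssim J\de\log(2+J)$. Now \eqref{chain2} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Reduction to sets}

Fix a grid of cubes of diameter $\de$ in $\R^N$.

\begin{lemma}\label{reduce}
Let $1\le p\le q\le\infty$. Suppose that $\|S_{2\de}E\|_{L^q(\sigma)}\le K|E|^{1/p}$ for every union $E$ of grid cubes contained in a unit ball. Then $\|\cK_\de\|_{L^p\to L^q(\sigma)}\lesssim LK$.
\end{lemma}

\begin{proof}
First let $f$ be supported in a ball of radius $1/2$. Let $f_Q$ be the average of $|f|$ on a cube $Q$, and normalize so that $\max f_Q=1$. Let $E_i$ be the union of the cubes with $2^{-i-1}<f_Q\le2^{-i}$.

If $Q$ meets $V_\de+x$, then $N_{2\de}(Q)$ contains a $k$-disc of radius $\de$ in $V+x$. These discs have bounded overlap, so
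\[
\cK_\de f\lesssim\sum_{i\ge0}2^{-i}S_{2\de}E_i.
\]
Each term has $L^q$ norm $\lesssim K\|f\|_p$. The terms with $2^{-i}\le\de^N$ together contribute $\lesssim K\de^N\lesssim K\|f\|_p$. This proves the bound for such $f$.

In general, split $f$ into pieces $f_\nu$ supported in disjoint cubes of diameter $1$. Each $V_\de+x$ meets $O(1)$ of these cubes, so $\cK_\de f\lesssim\sup_\nu\cK_\de f_\nu$. We conclude by using $\ell^p\subset\ell^q$.
\end{proof}

\section{An \texorpdfstring{$L^N$}{LN} estimate for sections}\label{sec4}

In this section we prove the following radial form of Theorem \ref{sym}.

\begin{theorem}\label{radial}
Let $N\ge2$, and let $E\subset B^N(0,2)$ be nonempty. There is a continuous function $r:S^{N-1}\to[\de,L^C]$ with the following properties.
\begin{enumerate}
\item $r(\theta)\lesssim r(\theta')$ whenever $|\theta-\theta'|\le4\de$.
\item $\int_{S^{N-1}}r^N\le L^C|N_\de(E)|$.
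\item $S_\de E(V)\le\int_{S^{N-1}\cap V}r^k\,d\cH^{k-1}$ for $k\in\{1,2\}$ and all $V\in G(k,N)$.
\end{enumerate}
\end{theorem}

\subsection{The envelope}

Let $x_1,\dots,x_M$ be a maximal $\de$-separated subset of $E$, so that $M\de^N\sim|N_\de(E)|$. On $\R^{3N}$ define
\[
u_i(q)=-\frac\de{\sqrt{\de^2+|q-x_i|^2}},\qquad g=\min_iu_i,\qquad U=\sup\{v:\ v\text{ psh},\ v\le g\}.
\]
For $u=-\de s^{-1/2}$ with $s=\de^2+|q|^2$, direct computation gives
\[
\bH(D^2u)=3\de s^{-3/2}(I-qq^*/s),\qquad\Phi(D^2u)=(3\de s^{-3/2})^N\de^2/s.
\]
So each $u_i$ is psh, and $\int\Phi(D^2u_i)=C\de^N$. The same computation shows that $-5(1+|q|^2)^{-1/2}$ is psh. This function lies below $g$, so
\begin{equation}\label{size}
-5(1+|q|^2)^{-1/2}\le U(q)\le g(q)<0.
\end{equation}
The upper regularization of $U$ is psh and lies below the continuous function $g$. Hence $U$ itself is psh. Like $g$, it is invariant under simultaneous rotation of the $q_a$ about the $e_1$-axis. Also $|U|\gtrsim1$ within distance $O(\de)$ of $E$.

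\begin{lemma}\label{harnack}
We have $|U(q)|\sim|U(q')|$ if $|q-q'|\lesssim\de$. For real points, we have $|U(x)|\sim|U(x')|$ if $|x-x'|\lesssim\de|x|$.
\end{lemma}

\begin{proof}
Let $\gamma q=Aq+h$, where $A\in GL_N(\R)$, $\|A-I\|\lesssim\de$ and $|h|\lesssim\de$. Since $|x_i|\le2$, we have $\de+|\gamma q-x_i|\lesssim\de+|q-x_i|$. Therefore $C\,g\circ\gamma\le g$ for some constant $C$. So $C\,U\circ\gamma$ is a psh function below $g$, which gives $C|U(\gamma q)|\ge|U(q)|$.

For the first claim take $A=I$. For the second take $h=0$ and $A=I+(x'-x)x^T/|x|^2$.
\end{proof}

\begin{lemma}\label{mass}
The function $U$ is $C^{1,1}$, and $\int_{\R^{3N}}\Phi(D^2U)\lesssim|N_\de(E)|$.
\end{lemma}

\begin{proof}
We have $g(q+h)+g(q-h)-2g(q)\le C\de^{-2}|h|^2$. So
\[
\tfrac12\big(U(\cdot+h)+U(\cdot-h)\big)-C\de^{-2}|h|^2
\]
is a psh function below $g$, and hence below $U$. Thus $D^2U\le2C\de^{-2}I$ in the sense of distributions. Since $\Delta U\ge0$, the Hessian is bounded.

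Almost every point $q_0$ is a point of twice differentiability with $\bH(D^2U(q_0))\ge0$. Fix such a point. If $U(q_0)=u_i(q_0)$ for some $i$, then $D^2U(q_0)\le D^2u_i(q_0)$, because $U\le u_i$. In this case $\Phi(D^2U(q_0))\le\Phi(D^2u_i(q_0))$.

If $U(q_0)<g(q_0)$, we claim that $\Phi(D^2U(q_0))=0$. Otherwise $\bH(D^2U(q_0))$ is positive definite. Let $P$ be the second order Taylor polynomial of $U$ at $q_0$, and put
\[
P'=P-\eta|q-q_0|^2+\eta\rho^2/2.
\]
For small $\eta$ this polynomial is psh. For $\rho$ small in terms of $\eta$, we have $P'<g$ on $B(q_0,\rho)$ and $P'<U$ on its boundary. Replacing $U$ by $\max(U,P')$ in this ball gives a psh function below $g$ that exceeds $U$ at $q_0$. This is a contradiction.

Therefore $\Phi(D^2U)\le\sum_i\Phi(D^2u_i)$ almost everywhere, and we integrate.
\end{proof}

\subsection{Upper bound on \texorpdfstring{$\R^N$}{RN}}

Let $\mathcal A=\{x\in\R^N:\de^{-1}\le|x|\le\de^{-5}\}$.

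\begin{proposition}\label{upper}
$\int_{\mathcal A}|U(x)|^N\,dx\lesssim L^{N+1}|N_\de(E)|$.
\end{proposition}

\begin{proof}
Let $q''$ be the component of $q$ orthogonal to the real points. Put $s=\de^2+|q''|^2$ and $\psi=\log s$. Then
\[
\bH(D^2\psi)=4s^{-1}\big(I-q''(q'')^*/s\big).
\]
So $\psi$ is psh, and $\Phi(D^2\psi)\gtrsim\de^{-2N}$ where $|q''|\le\de$. On the ball $\mathcal D=\{|q|<\de^{-8}\}$ we have $|\psi|\le17L$.

Fix $\lambda\in[\de^7,1]$, and define on $\mathcal D$
\[
w=-\frac{3\lambda}4+\frac{\lambda\psi}{68L},\qquad\widetilde U={\max}_{\lambda/4}(U,w).
\]
We have $-\lambda\le w\le-\lambda/2$. The function $\widetilde U$ is $C^{1,1}$ and psh. It equals $w$ on the open set $\{U<-2\lambda\}$. By \eqref{size}, it equals $U$ near $\partial\mathcal D$. Lemmas \ref{null} and \ref{mass} give
\[
\Big(\frac\lambda L\Big)^N\de^{-2N}\big|\{q\in\mathcal D:U(q)<-2\lambda,\ |q''|\le\de\}\big|\lesssim\int_{\mathcal D}\Phi(D^2\widetilde U)\lesssim|N_\de(E)|.
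\]
By Lemma \ref{harnack}, it follows that
\[
\big|\{x\in\mathcal A:|U(x)|>C\lambda\}\big|\lesssim L^N\lambda^{-N}|N_\de(E)|.
\]
On $\mathcal A$ we have $\de^6\lesssim|U|\le1$ by \eqref{size}. Summing over $O(L)$ dyadic values of $\lambda$ finishes the proof.
\end{proof}

\subsection{Lower bound on lines and planes}

\begin{proposition}\label{lower}
For $k\in\{1,2\}$ and $V\in G(k,N)$,
\[
S_\de E(V)\lesssim L^4\int_{\mathcal A\cap V}|U|^k\,d\cH^k.
\]
\end{proposition}

\begin{proof}
Fix $x\perp V$ such that $V+x$ meets $N_\de(E)$. Then $|x|\le3$. Choose orthonormal coordinates on $V+x$ with origin $x$. Let $J\ge1$ be the number of $k$-dimensional grid cubes of side $\de$ in $V+x$ that meet $N_\de(E)$. It suffices to bound $J\de^k$. By Lemma \ref{harnack},
\begin{equation}\label{shift}
|U(x+x')|\sim|U(x')|\qquad\text{for real $x'$ with }|x'|\ge\de^{-1}.
\end{equation}

Suppose that $k=1$ and $V=\R\theta$ with $|\theta|=1$. The function $\tau\mapsto|U(x+\theta\otimes\tau)|$ is superharmonic on $\R^3$. It is $\gtrsim1$ on $J$ balls of radius $\de$ centered on a bounded part of the $e_1$-axis. By \eqref{chain1} and \eqref{shift}, we have $|U(t\theta)|\gtrsim J\de/(Lt)$ for $t\in[\de^{-1},2\de^{-1}]$. Integrating in $t$ gives the result.

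Now suppose that $k=2$, and let $\theta_1,\theta_2$ be the chosen basis of $V$.

\emph{Step 1: smoothing and truncation.} Let $U_\de$ be a radial mollification of $U$ at scale $\de$, and put
\[
u_0(\tau,z)=-U_\de(x+\theta_1\otimes\tau+\theta_2\otimes z),\qquad\tau,z\in\R^3.
\]
By Lemma \ref{harnack}, $|U_\de|\sim|U|$. By \eqref{size}, there is a constant $C_1>3$ with $u_0\le(C_1-3)/|z|$. Set $\eta=\de^4$ and
\[
u=-{\max}_\eta\big(-u_0-2\eta,\ -C_1/|z|\big).
\]
Then $u=u_0+2\eta$ for $|z|\le1/\eta$, and this formula also defines $u$ at $z=0$. Moreover,
\[
u\sim u_0+\eta\quad\text{for }|z|\le C_1/\eta,\qquad u=C_1/|z|\quad\text{for }|z|\ge C_1/\eta.
\]
We have $\bH(D^2|z|^{-1})=0$ for $z\neq0$, so $-u$ is smooth and psh on $\R^6$. The values of $u$ at points within distance $O(\de)$ of each other are comparable. Finally, $u$ is invariant under simultaneous rotation of $\tau$ and $z$ about the $e_1$-axis.

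\emph{Step 2: the energy is superharmonic.} Define
\[
\cE(\tau)=\int_{\R^3}|\nabla_zu(\tau,z)|^2\,dz.
\]
The vector field $X=\nabla_\tau u$ has compact support in $z$, uniformly in $\tau$. So $\cE$ is smooth, and
\[
\int|\nabla_zX|^2\,dz=\int\big(|\nabla_z\cdot X|^2+|\nabla_z\times X|^2\big)\,dz.
\]
Differentiating and integrating by parts, we obtain
\[
\Delta\cE(\tau)=2\int\Big(|\nabla_z\cdot X|^2+|\nabla_z\times X|^2-\Delta_\tau u\,\Delta_zu\Big)\,dz.
\]
By \eqref{entries}, the integrand equals $|\bH_{12}|^2-\bH_{11}\bH_{22}$, where $\bH=\bH(-D^2u)\ge0$. Hence $\Delta\cE\le0$.

\emph{Step 3: the energy is large far away.} Group the $J$ squares into columns according to their $\theta_1$-coordinate. By dyadic pigeonholing, there are $J_1$ columns with at least $J_2$ squares each, where $J_1J_2\gtrsim J/L$.

Let $t'$ be the $\theta_1$-coordinate of the center of such a column, and let $|\tau-t'e_1|\le\de$. Then $u(\tau,\cdot)\gtrsim1$ on a chain of $J_2$ balls, so $\cE(\tau)\gtrsim J_2\de/L$ by \eqref{chain2}. Applying \eqref{chain1} to $\cE$, we get
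\begin{equation}\label{Elow}
\cE(te_1)\gtrsim\frac{J\de^2}{L^3t},\qquad t\in[\de^{-1},2\de^{-1}].
\end{equation}

\emph{Step 4: the energy is controlled by real values.} Fix such a $t$, and let $v(z)=u(te_1,z)$. This function is superharmonic and invariant under rotation about the $e_1$-axis. We can write
\[
v(z)=\int\frac{d\nu(z')}{|z-z'|},\qquad\cE(te_1)=4\pi\int v\,d\nu,
\]
where $\nu\ge0$ is supported in $\{|z|\le C_1/\eta\}$.

Take $z$ in this ball. Let $z_1$ be its first coordinate, and let $\rho$ be $\de$ plus its distance from the axis. We have $v\gtrsim v(z)$ on the $\de$-neighborhood of the circle obtained by rotating $z$. This circle contains $\sim\rho/\de$ points that are $\de$-separated. By \eqref{chain1}, $v(se_1)\gtrsim v(z)/L$ whenever $|s-z_1|\le\rho$. Therefore
\[
v(z)\lesssim\frac L\rho\int_{|s-z_1|\le\rho}v(se_1)\,ds\lesssim L\int_\R\frac{v(se_1)}{|z-se_1|}\,ds.
\]
Integrating against $\nu$ gives
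\[
\cE(te_1)\lesssim L\int_\R v(se_1)^2\,ds\lesssim L\int_{|s|\le C_1/\eta}|U(x+t\theta_1+s\theta_2)|^2\,ds+L\eta.
\]

We integrate this over $t\in[\de^{-1},2\de^{-1}]$ and use \eqref{shift} and \eqref{Elow}. The result is
\[
J\de^2\lesssim L^4\int_{\mathcal A\cap V}|U|^2\,d\cH^2+L^4\de^3.
\]
Since $J\ge1$, the last term can be absorbed into the left side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
Define
\[
r_0(\theta)=\Big(\int_{\de^{-1}}^{\de^{-5}}\big(\rho|U(\rho\theta)|\big)^N\frac{d\rho}\rho\Big)^{1/N}.
\]
By \eqref{size}, we have $\de\lesssim r_0\lesssim L$. Lemma \ref{harnack} gives (1) for $r_0$, and Proposition \ref{upper} gives $\int r_0^N\lesssim L^{N+1}|N_\de(E)|$. By Proposition \ref{lower}, polar coordinates and H\"older's inequality,
\[
S_\de E(V)\lesssim L^5\int_{S^{N-1}\cap V}r_0^k\qquad(k=1,2).
\]
So $r=L^6r_0$ has all the required properties.
\end{proof}

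\section{Proof of the main results}\label{sec5}

The sharpness assertions were proved in Section \ref{sec2}, except for the equality in Theorem \ref{linear} when $k=2$. We now prove the rest.

\begin{proof}[Proof of Theorem \ref{sym}]
Let $r$ be given by Theorem \ref{radial}, and put
\[
E^*=\{\rho\theta:\theta\in S^{N-1},\ 0\le\rho\le C_0r(\theta)\},
\]
where $C_0$ is a large constant. The volume bound follows from (2). We have
\[
\cH^k(E^*\cap V)=\frac{C_0^k}k\int_{S^{N-1}\cap V}r^k,
\]
so \eqref{symineq} follows from (3) when $k\le2$.

Let $k\ge3$. By Fubini's theorem, $S_\de E(P)\gtrsim S_\de E(V)$ for every two-dimensional subspace $P\subset V$. Applying (3) to $P$ and averaging over $P$, we get $\int_{S^{N-1}\cap V}r^2\gtrsim S_\de E(V)$. H\"older's inequality then gives $\int_{S^{N-1}\cap V}r^k\gtrsim S_\de E(V)^{k/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bush}]
The first inequality is trivial. Let $K=\|\cB_\de\|_{L^p\to L^q(\sigma)}$, and let $E$ be as in Lemma \ref{reduce}. After a translation, apply Theorem \ref{radial} to $E$ at scale $2\de$. For dyadic $\rho$, put
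\[
\Theta_\rho=\{\theta:\rho<r(\theta)\le2\rho\},\qquad
F_\rho=\{s\theta:0\le s\le1,\ \theta\in S^{N-1},\ \operatorname{dist}(\theta,\Theta_\rho)\le4\de\}.
\]
By (1) and (2), $|F_\rho|\lesssim L^C\rho^{-N}|E|$. The set $F_\rho$ contains all points $s\theta+h$ with $\theta\in\Theta_\rho\cap V$, $\frac12\le s\le\frac34$, $h\perp V$ and $|h|<\de$. Hence
\[
\cB_\de1_{F_\rho}(V)\gtrsim\cH^{k-1}(\Theta_\rho\cap V).
\]
By (3),
\[
\|S_{2\de}E\|_{L^q(\sigma)}\lesssim\sum_\rho\rho^k\|\cB_\de1_{F_\rho}\|_{L^q(\sigma)}\lesssim L^CK|E|^{1/p}\sum_\rho\rho^{k-N/p}.
\]
There are $O(L)$ values of $\rho$, all at most $L^C$, and $k-N/p\ge0$. Lemma \ref{reduce} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Fix $p>1+\max\{d/2,m\}$. First let $k=2$, and let $E\subset B^N(0,2)$ be nonempty. Form $E^*$ from Theorem \ref{radial} as above, and put $E^*_y=\{t:(t,B(t)y)\in E^*\}$. Then $E_y^*\subset\{|t|\le L^C\}$ and $S_\de E(V_y)\lesssim|E^*_y|$.

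The binary form $\det B$ has degree $d$, and its real zeros have multiplicity at most $m$. By the choice of $p$,
\[
\int_{|t|\le L^C}|\det B(t)|^{-\frac1{p-1}}\,dt\lesssim L^{C'}.
\]
The map $(t,y)\mapsto(t,B(t)y)$ is injective where $\det B(t)\ne0$. So H\"older's inequality gives
\begin{equation}\label{planar}
\int_YS_\de E(V_y)^p\,dy\lesssim L^{C}\int_Y\int_{E^*_y}|\det B(t)|\,dt\,dy\le L^C|E^*|\lesssim L^{C'}|N_\de(E)|.
\end{equation}

Now let $k\ge2$ be arbitrary. Rotate the $t$-variables so that $t=(t',s)\in P\times\R^{k-2}$. Let $E$ be as in Lemma \ref{reduce}, and let $F_s\subset\R^{2+d}$ be the slice of $N_{2\de}(E)$ at height $s$. Each slice of a translate of $V_y$ is a translate of $V'_y=\{(t',B(t',0)y)\}$. Therefore
\[
S_{2\de}E(V_y)\lesssim\int S_\de F_s(V'_y)\,ds,
\]
where $s$ ranges over a bounded set. By H\"older's inequality and \eqref{planar},
\[
\int_YS_{2\de}E(V_y)^p\,dy\lesssim L^C\int|N_\de(F_s)|\,ds\le L^C|N_{3\de}(E)|\lesssim L^C|E|.
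\]
Lemma \ref{reduce} gives the upper bound for $p(B)$.

For the lower bound when $k=2$, apply Lemma \ref{focus} with $A=0$. The set $T_\de$ contains a disc of radius $\sim\de^{1/d}$, so $p(B)\ge1+d/2$. If $m\ge1$, then $\det B$ vanishes to order $m$ along a line, so $p(B)\ge1+m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set of $\F$-lines through the origin of $\F^n$ is covered by $n$ bounded charts. Each chart is a nondegenerate linear family with $k=\dim_\R\F$ and $d=k(n-1)$, on which the invariant measure is comparable to Lebesgue measure. Theorem \ref{linear} gives $p_\CC(n)\le n$ and $p_\HH(n)\le2n-1$. The $\de$-ball gives $p_\CC(n)\ge n$. The lower bounds for $p_\HH(n)$ were proved in Sections \ref{small} and \ref{large}.
\end{proof}

\appendix
\section{Interpolation on Lagrangian planes}

We prove Lemma \ref{interp}. The method is to specialize some of the planes into a quadric. It is the method used by Hartshorne and Hirschowitz \cite{HH} for general lines in projective space.

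Identify $\CC^4$ with $\CC^2\otimes\CC^2$, with the symplectic form
\[
(\xi\otimes\eta,\ \xi'\otimes\eta')\longmapsto(\xi\cdot\xi')(\eta\wedge\eta').
\]
Put $\xi^\perp=(-\xi_2,\xi_1)$. For $\xi\cdot\xi\ne0$ and $\eta,\eta'\ne0$, the plane
\[
\Lambda(\xi,\eta,\eta')=\operatorname{span}\{\xi\otimes\eta,\ \xi^\perp\otimes\eta'\}
\]
is Lagrangian. If $\eta=\eta'$, it equals $\CC^2\otimes\eta$ and lies in the quadric $Q$ of tensors of rank at most one. If $\eta\wedge\eta'\ne0$, it does not lie in $Q$.

\begin{lemma}\label{two}
Let $\mathcal F$ be a space of forms $F(\xi,\eta)$ of bidegree $(e,e)$, with $\dim\mathcal F>e+1$. For generic $(\xi,\eta,\eta')$, the evaluations at $(\xi,\eta)$ and $(\xi^\perp,\eta')$ are linearly independent on $\mathcal F$.
\end{lemma}

\begin{proof}
Suppose not. Then the two evaluations are dependent for all $(\xi,\eta,\eta')$. For generic $\xi$, some evaluation at $(\xi^\perp,\eta')$ is nonzero, so all the evaluations at $(\xi,\eta)$ are proportional to it.

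Choose $\eta_0$ so that evaluation at $(\xi,\eta_0)$ is nonzero for generic $\xi$. Then $F(\cdot,\eta_0)=0$ implies $F=0$ for $F\in\mathcal F$. So $\mathcal F$ embeds in the space of binary forms of degree $e$, which has dimension $e+1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interp}]
We prove by induction on $e$ that some $j_e$ planes of the form $\Lambda(\xi,\eta,\eta')$ have the required property. The property is Zariski open in the parameters, so it then holds for a generic choice. For $e=0,1$, two distinct planes $\CC^2\otimes\eta$ already suffice.

Let $e\ge2$. Put $j'=j_{e-2}$ and $s=j_e-j'\ge0$. We have $j'\le(e-1)(e+10)/6+1$ and
\[
(e+1)^2(e+12)-(e-1)^2(e+10)-6(e+1)(e+4)=14e-22>0.
\]
It follows that $j_e\ge e+3+j'(e-1)/(e+1)$. Equivalently,
\begin{equation}\label{count}
j'\ge\tfrac12(e+1)(e+1-s)+(e+1).
\end{equation}

Take $s$ distinct planes $\CC^2\otimes\eta_i$. Let $\mathcal F$ be the space of forms of bidegree $(e,e)$ with $F(\cdot,\eta_i)=0$ for all $i$. Its dimension is $(e+1)\max\{e+1-s,0\}$.

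Add $j'$ generic planes $\Lambda(\xi,\eta,\eta')$ one at a time, and impose vanishing at $(\xi,\eta)$ and $(\xi^\perp,\eta')$. By Lemma \ref{two}, each plane lowers the dimension by $2$ as long as the dimension exceeds $e+1$. After that, each plane lowers it by at least $1$ until it is zero. By \eqref{count}, no nonzero form is left at the end.

Now let $h\in W$ vanish on all $s+j'$ planes. The form $F(\xi,\eta)=h(\xi\otimes\eta)$ satisfies all the conditions above, so $h$ vanishes on $Q$. Hence $h$ is the product of the equation of $Q$ and a form $h'$ of degree $e-2$. The $j'$ generic planes do not lie in $Q$, so $h'$ vanishes on them. By the induction hypothesis, $h'=0$.
\end{proof}

\end{document}
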